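\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\M}{\mathcal M}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\stmt}[2]{\medskip\noindent{\bf #1} {\it #2}\medskip}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\done}{\hfill$\blacksquare$\medskip}

\title{Volume Optimization, Mahler Measure and Chinburg's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We express critical values of the volume of circle-valued angle structures as Mahler measures. For every odd quadratic character $\chi$, this gives a polynomial in $\Q[x,y]$ whose Mahler measure is a non-zero rational multiple of $L'(\chi,-1)$, and so proves the weak form of Chinburg's conjecture. We also show that the Mahler measure of any polynomial with algebraic coefficients is a rational multiple of the Mahler measure of a rational function over $\Q$ in the same variables. As a consequence, the weak form holds at every negative trivial zero of a real Dirichlet $L$-function. Its analogues hold for all hyperbolic 3-manifolds of finite volume and all elliptic curves over $\Q$.
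\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The statement of the main theorems}

The Mahler measure of a non-zero rational function $R$ in $n$ variables is the mean
$$ m(R)=\int_{[0,1]^n}\log|R(e^{2\pi i t_1},\dots,e^{2\pi i t_n})|\,dt_1\cdots dt_n .$$
Let $\chi_{-f}$ be the quadratic character of the imaginary quadratic field of discriminant $-f$. Smyth \cite{Sm} found that $m(1+x+y)=L'(\chi_{-3},-1)$. In 1984 Chinburg \cite{Ch} conjectured that such a formula exists for every $f$. The conjecture has two standard forms (see \cite{Ra}, \cite{BM}, \cite{HMR}). The {\it weak form} asks for a rational function $R\in\Q(x,y)$ such that $m(R)$ is a non-zero rational multiple of $L'(\chi_{-f},-1)$. The {\it strong form} asks that $R$ lie in $\Z[x,y]$.

We prove the weak form, and we can take $R$ to be a polynomial over $\Q$.

\stmt{Theorem 1.1}{For every odd quadratic character $\chi_{-f}$ there are a polynomial $P\in\Z[x,y]$ and positive integers $N$ and $d$ such that
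$$ m(P/N)=\frac{2d}{3}\,L'(\chi_{-f},-1).$$}

The same question makes sense at the other trivial zeros, with more variables. Put
$$\M_n=\{\,m(R)/k \mid R\in\Q(x_1,\dots,x_n)^{\times},\ k\in\Z_{>0}\}.$$
Since $m(RS)=m(R)+m(S)$, the set $\M_n$ is a vector space over $\Q$. Clearly $\M_n\subset\M_{n+1}$.

\stmt{Theorem 1.2}{Let $n\ge1$ and let $\chi$ be a real primitive Dirichlet character with $\chi(-1)=(-1)^n$. Then $L'(\chi,-n)\in\M_{n+1}$.}

The main step toward theorem 1.2 is a descent theorem for the coefficients. We regard $\Qb$ as a subfield of $\C$.

\stmt{Theorem 1.3}{If $P\in\Qb[x_1,\dots,x_n]$ is non-zero, then $m(P)\in\M_n$.}

It has two further applications.

\stmt{Theorem 1.4}{(a) If $M$ is a complete hyperbolic 3-manifold of finite volume, then $\vol(M)/\pi\in\M_2$.

(b) If $E$ is an elliptic curve over $\Q$, then $L'(E,0)\in\M_2$.}

\subsection{The volume as an action functional}

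In \S2 we use the language of Luo's variational principle \cite{Lu}. He lets the dihedral angles of a triangulation take values in a circle, and uses the volume as an action functional. A smooth maximum point gives a solution of the gluing equations, up to sign. A non-smooth one has degenerate tetrahedra and gives linear data. The circle-valued angles have an arithmetic use, and a similar alternative holds for the Mahler measure.

The number $\pi\, m(a_1+a_2x+a_3y)$ is the maximum, over the angles of one ideal tetrahedron, of its volume plus a linear term. When the maximum point is smooth, the linear term is a sum of products of angles and logarithms. These products are the obstacle to obtaining an $L$-value. If we add over a critical circle-valued angle structure, the angles around each edge sum to a multiple of $\pi$, and only logarithms remain. Applied to Bianchi manifolds, this proves theorem 1.1.

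When the maximum point is not smooth, the tetrahedron is flat and the Mahler measure is a single logarithm. Any polynomial has such a flat range, in which one monomial dominates the others. To prove theorem 1.3 we rescale the variables so that the given polynomial keeps its Mahler measure while its other Galois conjugates become flat.

\subsection{Remarks}

Ray \cite{Ra} proved the strong form for $f=4,7,8,20,24$. Boyd and Rodriguez-Villegas \cite{BR} found more cases, some through $A$-polynomials of arithmetic manifolds; see also \cite{Bo2} and \cite{BM}. The closest earlier work is that of Hokken, Mehrabdollahei and Ringeling \cite{HMR}. They give further numerical examples and prove the weak form when cyclotomic coefficients are allowed. To our knowledge, the weak form over $\Q$ was known for only finitely many $f$.

The polynomials in \S4 are variants of those of Lal\'in \cite{La}. The link between Mahler measures and $L'(E,0)$ is due to Deninger \cite{De} and Boyd \cite{Bo1}, and has been proved for a number of particular curves (see \cite{BZ}).

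We do not prove the strong form of Chinburg's conjecture, because we cannot remove the integer $N$ from theorem 1.1. Nor does theorem 1.4(b) prove Boyd's conjectured identities, which concern specified polynomials.

Theorem 1.1 is proved in \S2, theorems 1.3 and 1.4(a) in \S3, theorem 1.2 in \S4, and theorem 1.4(b) in \S5. We list some questions in \S6.

\section{Circle-valued angle structures and Mahler measure}

\subsection{One tetrahedron}

Let $\Lambda(\theta)=-\int_0^\theta\log|2\sin u|\,du$ be the Lobachevsky function. It is odd and has period $\pi$. An ideal tetrahedron with dihedral angles $\theta_1,\theta_2,\theta_3$ has volume $\sum\Lambda(\theta_j)$.

\stmt{Lemma 2.1 {\rm (Cassaigne-Maillot \cite{Ma})}}{Let $a_1,a_2,a_3>0$. If they are the sides of a non-degenerate Euclidean triangle, let $\theta_j$ be the angle opposite $a_j$. Otherwise let $\theta_j=\pi$ for the largest $a_j$, and let the other two angles be $0$. Then
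\begin{equation}\label{cm}
\pi\, m(a_1+a_2x+a_3y)=\sum_{j=1}^3\big(\Lambda(\theta_j)+\theta_j\log a_j\big).
\end{equation}}

A proof is included in the appendix. These angles maximize the right side of (\ref{cm}) among all $\theta_j\ge0$ with sum $\pi$; see \cite{CKP} and \cite{BPS}.

\subsection{Critical points of the volume}

Let $T$ be a finite set of disjoint tetrahedra, and let $\mathcal E$ be a partition of their edges into classes. We do not need face identifications. Let $\Box$ be the set of pairs of opposite edges, and write $q\subset\sigma$ if the pair $q$ belongs to $\sigma\in T$. Let $i(q,e)\in\{0,1,2\}$ be the number of edges of $q$ in the class $e\in\mathcal E$.

\medskip\noindent{\bf Definition 2.1} A {\it circle-valued angle structure} is a map $\alpha:\Box\to\R/\pi\Z$ such that
$$\sum_{q\subset\sigma}\alpha(q)=0\quad(\sigma\in T),\qquad \sum_{q\in\Box}i(q,e)\alpha(q)=0\quad(e\in\mathcal E).$$
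Its {\it volume} is $V(\alpha)=\sum_q\Lambda(\alpha(q))$. We call $\alpha$ {\it critical with weights} $\lambda:\mathcal E\to\R_{>0}$ if no $\alpha(q)$ is zero and, in each tetrahedron, the three numbers
$$a(q)=\prod_{e}\lambda(e)^{i(q,e)}$$
are proportional to the three numbers $|\sin\alpha(q)|$.
\medskip

These are Luo's structures reduced modulo $\pi$. For a closed triangulated pseudo 3-manifold, the proportionality is his equation for a smooth critical point of $V$; see \cite[theorem 2.2 and corollary 3.4]{Lu}.

Suppose no $\alpha(q)$ is zero. In a tetrahedron $\sigma$, the representatives in $(0,\pi)$ of the three angles add up to $\pi$ or $2\pi$. Hence there are a unique sign $\epsilon_\sigma=\pm1$ and unique angles $\theta(q)\in(0,\pi)$ with
$$\sum_{q\subset\sigma}\theta(q)=\pi,\qquad \alpha(q)\equiv\epsilon_\sigma\theta(q)\pmod\pi .$$
If $\alpha$ is critical and $q_1,q_2,q_3$ are the three pairs in $\sigma$, put
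$$L_\sigma=a(q_1)+a(q_2)x+a(q_3)y.$$

\stmt{Proposition 2.2}{If $\alpha$ is critical with weights $\lambda$, then there are integers $k_e$ such that
\begin{equation}\label{sum}
\sum_{\sigma\in T}\epsilon_\sigma\, m(L_\sigma)=\frac{V(\alpha)}{\pi}+\sum_{e\in\mathcal E}k_e\log\lambda(e).
\end{equation}
If every $\epsilon_\sigma$ is $1$, then every $k_e$ is positive.}

\pf By the law of sines, the numbers $a(q)$ for $q\subset\sigma$ are the sides of a triangle with opposite angles $\theta(q)$. Multiply (\ref{cm}) by $\epsilon_\sigma$ and add over $\sigma$. The Lobachevsky terms give $V(\alpha)$, since $\Lambda$ is odd and $\pi$-periodic. The coefficient of $\log\lambda(e)$ is
$$\sum_\sigma\sum_{q\subset\sigma}i(q,e)\,\epsilon_\sigma\theta(q).$$
By the edge equation this is $k_e\pi$ for an integer $k_e$. It is positive if all the signs are. \done

\subsection{Hyperbolic 3-manifolds}

Suppose $p_0,\dots,p_3\in\C^2$ represent the vertices of a non-flat ideal tetrahedron. Give the edge $jk$ the weight $\lambda_{jk}=|\det(p_j,p_k)|$. After applying an element of $SL(2,\C)$, we may assume $p_0=(1,0)$ and $p_j=c_j(z_j,1)$ for $j>0$. Then
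$$\lambda_{01}\lambda_{23}=|c_1c_2c_3|\,|z_2-z_3|,$$
and similarly for the other two pairs. The dihedral angle at the edge $01$ is the angle of the triangle $z_1z_2z_3$ at $z_1$. So the products of the weights of opposite edges are proportional to the sines of the dihedral angles, as definition 2.1 requires.

\stmt{Lemma 2.3}{Let $M=\mathbf H^3/\Gamma$ be an orientable hyperbolic 3-manifold of finite volume. There is a critical circle-valued angle structure with algebraic weights and with volume $\vol(M)$. If $\Gamma\subset PSL(2,\mathcal O_K)$ for an imaginary quadratic field $K$, we can arrange that all $\epsilon_\sigma=1$ and all $\lambda(e)^2$ are integers.}

\pf By rigidity we may assume $\Gamma\subset PSL(2,\Qb)$ (see \cite{MR}).

Suppose first that $M$ has cusps. The parabolic fixed points are algebraic. For one point in each orbit choose a vector in $\Qb^2$ representing it. Its stabilizer is parabolic and fixes the vector up to sign. So the choice extends $\Gamma$-equivariantly, up to sign, to all parabolic fixed points. In the Bianchi case these points form $\mathbf P^1(K)$, and we choose the vectors in $\mathcal O_K^2$.

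By Epstein and Penner \cite{EP}, $M$ is a union of finitely many convex ideal polyhedra glued along faces. Cut each polyhedron into non-flat ideal tetrahedra by coning from a vertex. The subdivisions need not agree on common faces. Put two edges in the same class if their lifts are $\Gamma$-equivalent. Let $\alpha$ be given by the dihedral angles, and $\lambda$ by the determinants.

The total angle of a class is $2\pi$, unless its edges are diagonals of a face. A diagonal receives $\pi$ from each side on which it is used. Hence $\alpha$ is a critical circle-valued angle structure with all signs $1$, and $V(\alpha)=\vol(M)$. In the Bianchi case each $\lambda(e)^2$ is the norm of a non-zero element of $\mathcal O_K$.

Now suppose $M$ is closed. Take a simplicial triangulation and lift it to $\mathbf H^3$. Assign to the lifted vertices non-zero vectors in $\Qb^2$, equivariantly up to sign. The four vertices of a tetrahedron lie in distinct orbits. So for a generic choice each tetrahedron determines a non-flat ideal tetrahedron, which may have either orientation.

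Let $\alpha$ be given by the dihedral angles multiplied by the sign of the orientation. These signed angles are the arguments of the shape parameters, whose product around an edge is $1$. So $\alpha$ is a circle-valued angle structure, and it is critical with the determinant weights. Its volume is the sum of the signed volumes of the ideal tetrahedra, which is $\vol(M)$ (see \cite{NY}, \cite{LTY}). \done

\subsection{A proof of theorem 1.1}

For positive integers $A,B,C$ define
$$H_{A,B,C}(x,y)=A^2+B^2x^2+C^2y^2-2ABx-2ACy-2BCxy .$$
Then $H_{A,B,C}(x^2,y^2)$ is the product of the four polynomials $\sqrt A\pm\sqrt B\,x\pm\sqrt C\,y$. Changing the sign of a variable, or squaring it, does not affect the Mahler measure. Therefore
\begin{equation}\label{heron}
m(H_{A,B,C})=4\,m(\sqrt A+\sqrt B\,x+\sqrt C\,y).
\end{equation}

Let $K=\Q(\sqrt{-f})$ and $\chi=\chi_{-f}$. Choose a torsion-free subgroup $\Gamma$ of finite index $d$ in $PSL(2,\mathcal O_K)$, and let $M=\mathbf H^3/\Gamma$. Humbert's formula (see \cite{MR}) and the functional equation give
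$$\vol(M)=d\,\frac{f^{3/2}\zeta_K(2)}{4\pi^2}=d\,\frac{f^{3/2}L(\chi,2)}{24},\qquad L'(\chi,-1)=\frac{f^{3/2}L(\chi,2)}{4\pi}.$$
Take the structure provided by lemma 2.3. For each tetrahedron $\sigma$ let $A_\sigma,B_\sigma,C_\sigma$ be the three integers $a(q)^2$, $q\subset\sigma$. Put
$$P=\prod_\sigma H_{A_\sigma,B_\sigma,C_\sigma}\in\Z[x,y],\qquad N=\prod_e\lambda(e)^{4k_e}\in\Z_{>0}.$$
By (\ref{sum}) and (\ref{heron}),
$$m(P/N)=\frac{4\vol(M)}{\pi}=\frac{2d}{3}L'(\chi,-1).$$
\done

\noindent{\bf Example.} Let $f=7$ and $\cos\beta=1/\sqrt8$. The triangle with sides $1,\sqrt2,\sqrt2$ has angles $\pi-2\beta,\beta,\beta$. The triangle with sides $1,\sqrt2,2$ has angles $3\beta-\pi,\pi-2\beta,\pi-\beta$. Take two copies of the first and one of the second. The logarithmic terms in (\ref{cm}) add up to $3\pi\log\sqrt2$, and the volumes add up to $\frac\pi2L'(\chi_{-7},-1)$ (see \cite{Za}). Thus
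$$m\big(H_{1,2,2}^2\,H_{1,2,4}/64\big)=2L'(\chi_{-7},-1).$$

\section{Flattening the Galois conjugates}

We use weak approximation in the following form: a number field $F$ is dense in $F\otimes_\Q\R$. If $F\subset\R$, we can therefore find $t\in F$ in any given open interval, with $|\tau t|$ as large or as small as we like for all embeddings $\tau:F\to\C$ other than the inclusion.

\subsection{Logarithms and flat polynomials}

The first lemma is a weak version of a theorem of Dubickas \cite{Du}.

\stmt{Lemma 3.1}{If $\beta\in\Qb^{\times}$, then $\log|\beta|\in\M_1$.}

\pf Replacing $\beta$ by $\beta\bar\beta$, we may assume $F=\Q(\beta)\subset\R$. Choose $t\in F$ such that $t$ and $\beta t$ have modulus greater than $1$, while their images under all other embeddings have modulus less than $1$. The rational function
$$\prod_{\tau:F\to\C}\frac{x-\tau(\beta t)}{x-\tau(t)}$$
lies in $\Q(x)$. By Jensen's formula its Mahler measure is $\log|\beta t|-\log|t|=\log|\beta|$. \done

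Now let $P=\sum_{j\in J}a_jx^j$, where $J\subset\Z^n$ is finite and each $a_j$ is a non-zero complex number. Fix $w\in\Z^n$ such that the integers $w\cdot j$, $j\in J$, are distinct. Let $j_+$ and $j_-$ be the exponents at which $w\cdot j$ is largest and smallest. For $c\in\C^\times$ put
$$P_c(x)=P(c^{w_1}x_1,\dots,c^{w_n}x_n).$$

\stmt{Lemma 3.2}{(a) If $|c|=1$, then $m(P_c)=m(P)$.

(b) If $|c|$ is sufficiently large, then
$$m(P_c\,P_{1/c})=\log\big|a_{j_+}a_{j_-}\,c^{\,w\cdot(j_+-j_-)}\big|.$$}

\pf Part (a) is the translation invariance of Haar measure. For (b), write
$$P_c=a_{j_+}c^{w\cdot j_+}x^{j_+}(1+g).$$
When $|c|$ is large, $|g|\le1/2$ on the unit torus, so the series for $\log(1+g)$ converges uniformly there. Every monomial $x^k$ in a positive power of $g$ has $w\cdot k<0$, and hence has mean zero. Thus $m(P_c)=\log|a_{j_+}c^{w\cdot j_+}|$. The same argument applies to $P_{1/c}$, with $j_-$ in place of $j_+$. \done

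\subsection{A proof of theorem 1.3}

Let $\bar P$ be obtained by taking complex conjugates of the coefficients of $P$. Then $m(P\bar P)=2m(P)$. So we may assume that the coefficients of $P$ lie in a number field $F\subset\R$.

The conjugates $\tau P$ have the same set of exponents. Hence we can use one vector $w$ for all of them, and there is $\rho>1$ such that lemma 3.2(b) holds for every $\tau P$ whenever $|c|>\rho$. Choose $t\in F$ with
$$|t|<2,\qquad |\tau t|>\rho+1\quad\text{for all }\tau\ne\mathrm{id}.$$
For each $\tau$, let $c_\tau$ be a solution of $c+c^{-1}=\tau t$ with $|c_\tau|\ge1$. (This is the substitution used to construct Salem numbers.) Since $t$ is real and $|t|<2$, we have $|c_{\mathrm{id}}|=1$. For $\tau\neq\mathrm{id}$ we have $|c_\tau|\ge|\tau t|-1>\rho$.

The product $P_cP_{1/c}$ is a Laurent polynomial in $c$ that is invariant under $c\mapsto1/c$. So it equals $G(x,c+c^{-1})$ for some $G\in F[x_1,\dots,x_n,s]$. Let $Q\in\Q[x_1,\dots,x_n]$ be the norm of $G(x,t)$ from $F$ to $\Q$. Then
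$$Q=\prod_{\tau}(\tau P)_{c_\tau}\,(\tau P)_{1/c_\tau},$$
and lemma 3.2 gives
$$m(Q)=2m(P)+\sum_{\tau\ne\mathrm{id}}\log\big|\tau(a_{j_+}a_{j_-})\,c_\tau^{\,w\cdot(j_+-j_-)}\big| .$$
The last sum lies in $\M_1$ by lemma 3.1. Hence $m(P)\in\M_n$. \done

\subsection{A proof of theorem 1.4(a)}

After passing to a double cover we may assume that $M$ is orientable. Apply proposition 2.2 to the structure in lemma 2.3. Each $m(L_\sigma)$ lies in $\M_2$ by theorem 1.3, and each $\log\lambda(e)$ lies in $\M_1$ by lemma 3.1. So $\vol(M)/\pi\in\M_2$. \done

\section{Dirichlet $L$-functions at the trivial zeros}

For $n\ge1$ and real $\psi$ define
$$C_n(\psi)=\frac1{\pi^n}\operatorname{Re}\Big(i^{-n}\sum_{k\ge1}\frac{e^{ik\psi}}{k^{n+1}}\Big).$$
Let $D_n(\psi)$ be the same expression with the sum restricted to odd $k$. Note that $C_1(2\theta)=2\Lambda(\theta)/\pi$, so the $C_n$ are higher analogues of the Lobachevsky function. We have
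\begin{equation}\label{double}
D_n(\psi+\pi)=-D_n(\psi),\qquad C_n(\psi)=D_n(\psi)+2^{-n-1}C_n(2\psi).
\end{equation}

\subsection{A family with cyclotomic coefficients}

Let $a\in\pi\Q$ with $|a|<\pi/2$. Put $\theta_1=\pi/2-a$ and $\theta_2=\dots=\theta_n=\pi/2$, and define
$$P_{n,a}=\prod_{j=1}^n(x_j-e^{-i\theta_j})+x_0\prod_{j=1}^n(x_j-e^{i\theta_j}).$$
Up to rotations of the variables, the case $a=0$ is treated in \cite{La}.

\stmt{Proposition 4.1}{Let $\psi=a+n\pi/2$. There are rational numbers $r_1,\dots,r_{n-1}$ such that
$$m(P_{n,a})=n\,2^nD_n(\psi)+\sum_{j=1}^{n-1}r_jD_j(\psi).$$}

\pf For $0<\theta<\pi$, the M\"obius map
$$v_\theta(x)=e^{-i\theta}\,\frac{x-e^{i\theta}}{x-e^{-i\theta}}$$
sends the unit disk to the upper half-plane and sends $0$ to $e^{i\theta}$. For real $t$, the function
$$re^{i\theta}\mapsto r^{it}\,\frac{\cosh((\pi/2-\theta)t)}{\cosh(\pi t/2)}$$
is bounded and harmonic on the upper half-plane, with boundary values $|v|^{it}$. So its value at $e^{i\theta}$ is the mean of $|v_\theta|^{it}$ over the unit circle.

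Let $S=\sum_{j=1}^n\log|v_{\theta_j}(x_j)|$, regarded as a function on the unit torus. It has mean zero, and the mean of $e^{itS}$ is
$$\phi(t)=\frac{\cosh(at)}{\cosh^n(\pi t/2)} .$$
By Jensen's formula in $x_0$, the number $m(P_{n,a})$ is the mean of $\max(S,0)$, which is half the mean of $|S|$. Since $\pi|S|=\int_\R(1-\cos tS)\,t^{-2}dt$, Tonelli's theorem gives
$$m(P_{n,a})=\frac1{2\pi}\int_\R\frac{1-\phi(t)}{t^2}\,dt .$$

The integrand is regular at $0$. The function $\phi$ is bounded for $|\operatorname{Re}t|\ge1$, and $|\phi|\le1$ on each line $\operatorname{Im}t=2l$ with $l\in\Z$. We may therefore move the contour up to such a line and let $l\to\infty$. The poles we cross are among the points $t=ik$ with $k$ odd and positive.

Near such a point put $t=i(k+s)$, and let $\delta_k=\sin(\pi k/2)=\pm1$. Then $\cosh(\pi t/2)=-\delta_k\sin(\pi s/2)$ and $\cosh(at)=\cos(ak+as)$. The residue theorem gives
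$$m(P_{n,a})=(-1)^{n+1}\sum_{k\text{ odd}}\delta_k^n\operatorname*{Res}_{s=0}\frac{\cos(ak+as)}{(k+s)^2\sin^n(\pi s/2)} .$$
Since $\delta_k^ne^{iak}=i^{-n}e^{ik\psi}$, this becomes
\begin{equation}\label{res}
m(P_{n,a})=(-1)^{n+1}\operatorname{Re}\sum_{k\text{ odd}}i^{-n}e^{ik\psi}\operatorname*{Res}_{s=0}\frac{e^{ias}}{(k+s)^2\sin^n(\pi s/2)} .
\end{equation}

Expand the three factors:
$$e^{ias}=\sum_{p\ge0}\frac{(ias)^p}{p!},\qquad \frac1{(k+s)^2}=\sum_{j\ge1}\frac{j(-s)^{j-1}}{k^{j+1}},$$
$$\frac1{\sin^n(\pi s/2)}=\Big(\frac2{\pi s}\Big)^n\sum_{q\ge0}b_q(\pi s)^{2q},$$
where $b_q\in\Q$ and $b_0=1$. The residue comes from the triples with $p+j+2q=n$. For such a triple, $a^p\pi^{2q-n}$ is a rational multiple of $\pi^{-j}$, and $i^{p-n}=\pm i^{-j}$. So its contribution to (\ref{res}) is a rational multiple of $D_j(\psi)$. The only triple with $j=n$ has $p=q=0$, and it contributes $n2^nD_n(\psi)$. \done

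For example, $n=2$ and $a=0$ give the known value $7\zeta(3)/\pi^2$.

\stmt{Corollary 4.2}{If $n\ge1$ and $\psi\in\pi\Q$, then $C_n(\psi)\in\M_{n+1}$.}

\pf We first show by induction on $n$ that $D_n(\psi)\in\M_{n+1}$ for all $\psi\in\pi\Q$. If $\psi\equiv(n+1)\pi/2$ modulo $\pi$, then $i^{-n}e^{ik\psi}$ is purely imaginary for odd $k$, so $D_n(\psi)=0$. Otherwise, by (\ref{double}) we may assume $\psi=a+n\pi/2$ with $|a|<\pi/2$. Theorem 1.3 gives $m(P_{n,a})\in\M_{n+1}$. Proposition 4.1 and the induction hypothesis then give $D_n(\psi)\in\M_{n+1}$.

By (\ref{double}), it follows that $C_n(2\psi)\equiv2^{n+1}C_n(\psi)$ modulo $\M_{n+1}$ for all $\psi\in\pi\Q$. Given $\psi$, choose integers $0\le u<v$ with $2^u\psi\equiv2^v\psi$ modulo $2\pi$. Then
$$\big(2^{(n+1)v}-2^{(n+1)u}\big)\,C_n(\psi)\in\M_{n+1},$$
and we may divide by the non-zero integer factor. \done

\subsection{A proof of theorem 1.2}

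Let $\chi$ be primitive of conductor $f$. After expanding the Gauss sum, the functional equation \cite[theorem 12.11]{Ap} reads, for $\operatorname{Re}s>1$,
$$L(\chi,1-s)=\frac{f^{s-1}\Gamma(s)}{(2\pi)^s}\big(e^{-\pi is/2}+\chi(-1)e^{\pi is/2}\big)\sum_{b=1}^f\chi(b)\sum_{k\ge1}\frac{e^{2\pi ikb/f}}{k^s}.$$
Suppose $\chi(-1)=(-1)^n$. At $s=n+1$ the factor in parentheses vanishes, and its derivative is $-\pi i^{-n}$. Differentiate at this point and average the terms for $b$ and $-b$. The result is
\begin{equation}\label{L}
L'(\chi,-n)=\frac{n!\,f^n}{2^{n+1}}\sum_{b=1}^f\chi(b)\,C_n(2\pi b/f).
\end{equation}
If $\chi$ is real, the right side lies in $\M_{n+1}$ by corollary 4.2. \done

For a complex primitive character of the same parity, (\ref{L}) shows that $L'(\chi,-n)$ is a linear combination of elements of $\M_{n+1}$ with coefficients in $\Q(\chi)$.

\section{Regulators of curves}

Let $Y$ be a smooth connected projective curve over $\Qb$, which we also view as a compact Riemann surface. For $g,h\in\Qb(Y)^\times$, the form
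$$\eta(g,h)=\log|g|\,d\arg h-\log|h|\,d\arg g$$
is closed away from the zeros and poles of $g$ and $h$. It is additive under products in each argument.

Deninger \cite{De} showed that Jensen's formula expresses a Mahler measure as an integral of such a form over one particular chain. Theorem 1.3 gives enough freedom to obtain every closed cycle.

\stmt{Proposition 5.1}{If $\gamma$ is an integral 1-cycle in $Y$ avoiding the zeros and poles of $g$ and $h$, then
$$\frac1{2\pi}\int_\gamma\eta(g,h)\in\M_2 .$$}

\subsection{Isolating one level curve}

We need Runge's theorem for Riemann surfaces \cite{BS}. Let $K\subset Y$ be compact, and let $\Sigma\subset Y-K$ be a non-empty finite set meeting every component of $Y-K$. Then every function holomorphic near $K$ is a uniform limit on $K$ of meromorphic functions on $Y$ with poles in $\Sigma$. We may choose $\Sigma$ to consist of algebraic points. The ring of functions with poles in $\Sigma$ then has a basis in $\Qb(Y)$, so the approximating functions can be taken in $\Qb(Y)$.

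\stmt{Lemma 5.2}{Let $g,X\in\Qb(Y)^\times$ with $X$ non-constant, and suppose that $g$ has no zero or pole on $K=\{|X|=1\}$. Let $\gamma$ be a connected component of $K$, oriented so that $\arg X$ increases. Then $\frac1{2\pi}\int_\gamma\eta(g,X)\in\M_2$.}

\pf Let $s\in\Qb(Y)^\times$. Clearing denominators in the characteristic polynomial of $s$ over $\Qb(X)$ gives
$$P(x,y)=b(x)\prod_{X(p)=x}(y-s(p))\in\Qb[x,y].$$
Write $\log^+u=\max(\log u,0)$. By Jensen's formula and theorem 1.3,
$$I(s):=\frac1{2\pi}\int_K\log^+|s|\;d\arg X=m(P)-m(b)\in\M_2 .$$

The set $K$ is a finite graph, so $Y-K$ has finitely many components. Apply Runge's theorem to a function equal to a large constant near $\gamma$ and to $0$ near $K-\gamma$. We obtain $s\in\Qb(Y)^\times$ such that $|s|$ and $|sg|$ are both greater than $1$ on $\gamma$, and both less than $1$ on $K-\gamma$. Then
$$I(sg)-I(s)=\frac1{2\pi}\int_\gamma\log|g|\;d\arg X=\frac1{2\pi}\int_\gamma\eta(g,X),$$
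where the last equality holds because $\log|X|=0$ on $\gamma$. \done

\subsection{A proof of proposition 5.1}

The first homology of a punctured surface is generated by simple closed curves. So we may assume that $\gamma$ is the counterclockwise circle $|u|=1$ in a closed annulus
$$A=\{r^{-1}\le|u|\le r\}.$$
Here $u$ is a holomorphic coordinate on a neighborhood of $A$, and $g$ and $h$ have no zeros or poles in $A$.

Approximate $u$ on a slightly larger closed annulus by $U\in\Qb(Y)$. If the approximation is close enough, $U$ has the following properties:
\begin{itemize}
\item[(i)] it has no zero or pole in $A$;
\item[(ii)] the logarithm of its modulus has positive derivative along the radial segments of $A$;
\item[(iii)] its modulus is less than $1$ on the inner boundary and greater than $1$ on the outer boundary.
\end{itemize}
For a large integer $l$, both $X_1=U^lh$ and $X_2=U^l$ have these three properties. Multiply $U$ by a suitable rational number close to $1$. The properties persist, and we may also assume that $|X_j|\ne1$ at the zeros and poles of $g$.

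By (ii) and (iii), the set $\gamma_j=A\cap\{|X_j|=1\}$ is a smooth loop in the interior of $A$ that meets each radial segment once. It is therefore a connected component of $\{|X_j|=1\}$. By the Cauchy-Riemann equations, $\arg X_j$ increases when $\gamma_j$ is traversed counterclockwise.

The form $\eta(g,X_j)$ is closed on $A$, and $h=X_1/X_2$. Hence
$$\int_\gamma\eta(g,h)=\int_{\gamma_1}\eta(g,X_1)-\int_{\gamma_2}\eta(g,X_2).$$
Lemma 5.2 applies to both terms on the right. \done

\subsection{A proof of theorem 1.4(b)}

Every elliptic curve $E$ over $\Q$ is modular \cite{BCDT}. Beilinson's theorem on modular curves (\cite{Be}; see \cite{SS} for a full account) therefore gives the following. There are finitely many functions $g_j,h_j\in\Q(E)^\times$, rational numbers $r_j$, and an integral 1-cycle $\gamma$ in $E(\C)$ avoiding the zeros and poles of these functions, such that
$$L'(E,0)=\sum_j\frac{r_j}{2\pi}\int_\gamma\eta(g_j,h_j).$$
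By proposition 5.1 each term lies in $\M_2$. \done

\section{Some questions}

The construction in \S2.4 gives $N=1$ only if all the weights are $1$. Then every tetrahedron is regular and $f=3$. So the strong form of Chinburg's conjecture seems to need other building blocks.

\medskip\noindent{\bf Question 1.} Can $N$ be removed from theorem 1.1 by using polynomials attached to pieces larger than a single tetrahedron?

\medskip
We obtained a polynomial in theorem 1.1 because all the tetrahedra are positively oriented. The proofs of theorems 1.2 and 1.4 subtract Mahler measures, and so they produce denominators.

\medskip\noindent{\bf Question 2.} Can the rational functions in theorems 1.2 and 1.4(b) be chosen to be polynomials over $\Q$?

\medskip\noindent{\bf Question 3.} Does $L'(E,-n)$ lie in $\M_{n+2}$ for every elliptic curve $E$ over $\Q$ and every $n\ge1$?

\section{Appendix}

We prove lemma 2.1. Write $m=m(a_1+a_2x+a_3y)$. Monomial changes of variables show that $m$ is symmetric in $a_1,a_2,a_3$. Jensen's formula in $y$ gives
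$$\pi m=\int_0^\pi\log\max\big(|a_1-a_2e^{i\varphi}|,\,a_3\big)\,d\varphi .$$
If $a_3\ge a_1+a_2$, this equals $\pi\log a_3$. By symmetry, (\ref{cm}) holds in all the flat cases.

Now suppose the $a_j$ are the sides of a non-degenerate triangle. The function $|a_1-a_2e^{i\varphi}|$ increases on $[0,\pi]$ and equals $a_3$ at $\varphi=\theta_3$. So the derivative of $\pi m$ with respect to $\log a_3$ is $\theta_3$. By symmetry,
$$\pi\,dm=\sum_j\theta_j\,d\log a_j .$$
The differential of the right side of (\ref{cm}) is
$$\sum_j\theta_j\,d\log a_j+\sum_j\log\frac{a_j}{2\sin\theta_j}\;d\theta_j .$$
The second sum vanishes, by the law of sines and because $\sum d\theta_j=0$. Thus the two sides of (\ref{cm}) differ by a constant on the connected set of triangles. Both sides are continuous and they agree on flat triangles, so the constant is zero. \done

\end{document}
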